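# From the many-body Schrödinger equation to the Hubbard model and the discrete NLS equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons or fermions in $\mathbb R^3$, in a deep periodic potential $\lambda^2V$, with a repulsive interaction of scattering length $a$. We prove that their local dynamics is that of the Hubbard model with $U=8\pi a\int w^4$, where $w$ is the Wannier function. The error per particle is exponentially small in $\lambda$ for exponentially many tunnelling times. The estimate is uniform in $N$, so it applies at positive density in arbitrarily large systems. For condensates we also derive the discrete nonlinear Schrödinger equation from the $N$-body equation, with no relation imposed between $N$ and $\lambda$.

## 1. Introduction

Atoms in a deep optical lattice are described by tight-binding models: the discrete nonlinear Schrödinger equation (DNLS) for a condensate, and the Hubbard model in general [11]. The basic question is whether these models follow from the Schrödinger equation of the atoms.

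**Previous results.**

- *One particle.* The linear tight-binding reduction is well understood [5, 7, 9, 19, 24, 25].
- *Mean-field dynamics.* Pelinovsky and Schneider [20] derived DNLS from the one-dimensional Gross–Pitaevskii equation for special potentials. Sacchetti [23] did so for general deep wells, with exponentially small error for $O(1)$ tunnelling times. See [2] for finitely many wells and [1] for two dimensions. These works take the Gross–Pitaevskii equation as given, so they do not cover Mott states or fermions.
- *Many particles.* Rougerie and Spehner [22] and Olgiati, Rougerie and Spehner [18] studied ground states of mean-field bosons in two wells and justified a two-mode description. Büchler [4] computed Hubbard parameters from the two-body problem, at a physics level of rigour.

To my knowledge, Hubbard dynamics on an extended lattice has not been derived from the continuum.

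**New results.** Theorem 1 gives this derivation for both statistics, uniformly in $N$. It assumes neither condensation nor weak coupling in the lattice model. Theorem 2 derives DNLS in three dimensions directly from the $N$-body equation.

**Method.** Two difficulties arise that are absent from [23].

First, projecting onto the lowest band gives the wrong model. It produces the integral of the pair potential in place of $8\pi a$. The higher bands are almost empty, but they change $U$ at leading order. We show that the discrepancy is a time derivative, up to small errors. The corrector is built from the zero-energy scattering solution, as in derivations of the Gross–Pitaevskii equation [3, 6].

Second, global norm estimates lose a factor that grows with $N$, so one needs locality. The continuum Lieb–Robinson bounds I know require regularized interactions [8, 10] or one dimension [13]. We avoid them. Using only energy conservation, we prove that the lowest-band state approximately solves the Hubbard equations of motion. We then prove that approximate solutions are stable. That step adapts the occupation truncation of Kuwahara, Vu and Saito [12], in the spirit of [14].

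## 2. Setting and results

### One particle

Let $V\ge0$ be smooth and $\mathbb Z^3$-periodic. Assume that it vanishes exactly on $\mathbb Z^3$, with nondegenerate Hessian there. Put
$$h=-\Delta+\lambda^2V-E,\qquad E=\inf\operatorname{spec}(-\Delta+\lambda^2V).$$
The semiclassical parameter of [23] is $1/\lambda$. We use the following classical facts, valid for large $\lambda$ [9, 19, 25].

- **(F1)** $0\le E\le C\lambda$. The lowest Bloch band of $h$ is an interval $[0,J]$, and all other bands lie in $[c\lambda,\infty)$.
- **(F2)** $e^{-C\lambda}\le J\le e^{-c\lambda}$.
- **(F3)** There is a real normalized $\varphi\in C_c^\infty(B(0,\frac14))$ with $\|\varphi\|_{H^s}\le\lambda^{C_s}$ and $\|(h-e_\lambda)\varphi\|\le e^{-c\lambda}$ for some $e_\lambda=o(\lambda)$. It is a cut-off single-well ground state.

Let $P$ be the projection onto the lowest band and $Q=1-P$. For $n\in\mathbb Z^3$ write $\varphi_n=\varphi(\cdot-n)$, and likewise $w_n$.

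**Lemma 1.** *There is a real function $w=\varphi+r$ such that $(w_n)$ is an orthonormal basis of $\operatorname{Ran}P$ and $|\partial^jr(x)|\le e^{-c\lambda(1+|x|)}$ for $|j|\le2$.*

This is essentially Carlsson's construction [5]; a proof is in Section 3.

The hopping amplitudes $\tau_n=\langle w_n,hw_0\rangle/J$ satisfy $|\tau_n|\le1$. Lemma 1 gives $J|\tau_n|\le e^{-c\lambda|n|}$. By (F2) we can therefore fix $R_0$, independent of $\lambda$, with
$$\sum_{|n|>R_0}|\tau_n|\le e^{-c\lambda}.\tag{1}$$
For the usual lattice $V(x)=\sum_iV_0(x_i)$ one may take $R_0=1$, by the one-dimensional theory [19, 23]. The hopping is then between nearest neighbours.

### Many particles

Let $v\ge0$ be bounded, radial and compactly supported, with scattering length $1$. Thus there is a function $0\le\omega\le1$ with $(-2\Delta+v)(1-\omega)=0$ and $\omega(x)=1/|x|$ for large $|x|$. It satisfies $\int v(1-\omega)=8\pi$; see [15, App. C]. The potential $v_a=a^{-2}v(\cdot/a)$ has scattering length $a$.

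We consider $N$ bosons or fermions with one-particle space $L^2(\mathbb R^3;\mathbb C^q)$ and Hamiltonian
$$H=\mathcal T+\mathcal V+J\sum_jW(x_j),\qquad \mathcal T=\sum_jh_j,\qquad\mathcal V=\sum_{i<j}v_a(x_i-x_j).$$
Here $W$ is a bounded real external potential.

Let $\psi(f)=\int\overline{f(x)}\,\psi_x\,dx$ be the annihilation operator, and let $b_{n\sigma}$ annihilate $w_n$ with spin $\sigma$. Set
$$\mathcal N_n=\sum_\sigma b_{n\sigma}^*b_{n\sigma},\qquad\mathcal N_X=\sum_{n\in X}\mathcal N_n,\qquad\mathcal N_Q=d\Gamma(Q),$$
$$U=8\pi a\int w^4,\qquad u=U/J,\qquad\xi_n=\langle w_n,Ww_n\rangle.$$
The Hubbard Hamiltonian is
$$H_{\rm Hub}=\sum_{|n-m|\le R_0}\sum_\sigma\tau_{n-m}b_{n\sigma}^*b_{m\sigma}+\sum_n\xi_n\mathcal N_n+\frac u2\sum_n\mathcal N_n(\mathcal N_n-1).$$
It is a bounded operator on the $N$-particle space and acts trivially on the higher bands. We measure time in units of the tunnelling time $1/J$ and compare
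$$\Psi_t=e^{-itH/J}\Psi_0,\qquad\Psi_t^{\rm Hub}=e^{-itH_{\rm Hub}}\Psi_0.$$

For finite $X\subset\mathbb Z^3$, let $\mathcal F_X$ be the Fock space of the modes $b_{n\sigma}$ with $n\in X$. Let $\varrho_X(\Psi)$ be the reduced density matrix of $\Psi$ on $\mathcal F_X$. Write $\Lambda_R=\{n:|n|_\infty\le R\}$.

### Results

There are $\delta,\lambda_0>0$, depending only on $V,v,q,R_0$, such that the following two theorems hold for all $\lambda\ge\lambda_0$, with
$$K=\lfloor e^{\delta\lambda}\rfloor .$$
In both, $\|W\|_\infty\le K$, and $\Psi_0\in H^1$ is normalized and satisfies
$$\langle\Psi_0,(\mathcal T+\mathcal V)\Psi_0\rangle\le K^3JN.\tag{2}$$

**Theorem 1 (Hubbard model).** *Let $N\ge1$ be arbitrary and $0<u\le K$. Assume*
$$\sum_n\langle\Psi_0,\mathcal N_n^{16}\Psi_0\rangle\le KN.\tag{3}$$
*Then for $0\le t\le K$ we have $\langle\Psi_t,\mathcal N_Q\Psi_t\rangle\le N/K$ and*
$$\frac1N\sum_{z\in\mathbb Z^3}\operatorname{Tr}\Big|\varrho_{z+\Lambda_K}(\Psi_t)-\varrho_{z+\Lambda_K}(\Psi_t^{\rm Hub})\Big|\le\frac1K .$$

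**Theorem 2 (DNLS).** *Consider spinless bosons. Let $N\ge2$ be arbitrary and $0<\mu:=(N-1)u\le K$. Let $g(t)$ be a solution of*
$$i\dot g_n=\sum_{|n-m|\le R_0}\tau_{n-m}g_m+\xi_ng_n+\mu|g_n|^2g_n,\qquad\|g\|_{\ell^2}=1.$$
*Put $\phi_t=\sum_ng_n(t)w_n$, and let $\alpha(t)=1-N^{-1}\|\psi(\phi_t)\Psi_t\|^2$ be the fraction of particles outside $\phi_t$. Then*
$$\alpha(t)\le e^{4\mu t}\Big(\alpha(0)+\frac1N+\frac1K\Big),\qquad0\le t\le K.$$

**Remarks.**

1. For lowest-band initial states, (2) follows from the other hypotheses of either theorem (Section 3). For fermions, (3) always holds. Thus Theorem 1 covers every fermionic lowest-band state, and every bosonic one with bounded occupations, such as a Mott state of any size. Theorem 2 covers $\phi_0^{\otimes N}$.
2. In Theorem 1, all but $NK^{-1/2}$ of the boxes have error at most $K^{-1/2}$. For a system occupying about $N$ sites, the exceptional fraction is exponentially small. If $N\le K^{1/2}$, there are no exceptional boxes.
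3. Strong coupling $u\gg1$ is allowed, and the time range includes the superexchange time $t=u$.
4. The exponents are not optimized. Hard cores, attractive interactions and equilibrium states are not treated.

## 3. Preliminaries

**Proof of Lemma 1.** By (F1) and (F3), $\|Q\varphi\|\le e^{-c\lambda}$.

Let $F$ be bounded and Lipschitz with $|\nabla F|\le\vartheta\lambda\sqrt V$, and put $h_+=h+E+\lambda$. Then
$$\|h_+^{-1/2}(e^Fhe^{-F}-h)h_+^{-1/2}\|\le2\vartheta+\vartheta^2.$$
On the circle $|z|=c\lambda/2$, (F1) gives $\|h_+^{1/2}(h-z)^{-1}h_+^{1/2}\|\le C$. For small fixed $\vartheta$, a Neumann series and the Riesz formula yield $\|e^FPe^{-F}\|\le C$.

Take for $F$ truncations of $\vartheta\lambda d$, where $d$ is the distance to $0$ in the metric $V\,dx^2$. Since $d(x)\ge c|x|-C$, we obtain $\|e^{c\lambda|x|}Q\varphi\|\le e^{C\lambda}$. Hölder's inequality then gives $\|e^{c\lambda(1+|x|)}Q\varphi\|\le1$ with a smaller $c$. By elliptic regularity, $\|Q\varphi\|_{H^s}\le\lambda^{C_s}$. Interpolation on unit cubes shows that $Q\varphi$ obeys the pointwise bounds claimed for $r$.

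The Gram matrix $\langle P\varphi_n,P\varphi_m\rangle=\delta_{nm}-\langle Q\varphi_n,Q\varphi_m\rangle$ is a convolution. For small $c$, its kernel is $e^{-c\lambda}$-close to the identity in the Banach algebra with norm $\sum_ne^{c\lambda|n|}|\gamma_n|$. By the binomial series, so is the kernel $\gamma$ of its inverse square root.

The function $w=\sum_m\gamma_mP\varphi_m$ has orthonormal translates and satisfies the stated bounds. Its Bloch transform is a unit vector in almost every fibre of $\operatorname{Ran}P$. These fibres are one-dimensional, so the translates form a basis. ∎

### Conventions

Fix $\eta=e^{-c\lambda}$ with $c$ so small that $J^{1/8}\le\eta$, the sum in (1) is at most $\eta$, and $|\partial^jr(x)|\le\eta e^{-|x|}$. Put
$$M=K^{1000},\qquad\ell=J^{1/4}.$$
We take $\delta$ small and then $\lambda_0$ large, so that $\lambda\le M\le1/\eta$.

We write $s\lesssim s'$ if $s\le M^Cs'$. Constants $C$ depend only on $V,v,q,R_0$, and in particular not on $N$ or $\delta$. At the end we choose $\delta$ so small that the finitely many bounds $M^C\eta^{1/3}$ that arise are at most $1/M$.

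For a family of numbers indexed by $\mathbb Z^3$, write
$$f_n=O_1(s)\ \text{ if }\ \sum_n|f_n|\lesssim sN,\qquad f_n=O_2(s)\ \text{ if }\ \sum_n|f_n|^2\lesssim s^2N.$$
By Cauchy–Schwarz, $O_2(s)O_2(s')=O_1(ss')$. All estimates are uniform in $0\le t\le K$. We abbreviate $\Psi=\Psi_t$ and $\langle A\rangle_t=\langle\Psi_t,A\Psi_t\rangle$.

Spin indices are suppressed. In $\pi_{xy}:=\psi_y\psi_x$ the fields carry fixed spins $\sigma',\sigma$, and $b_nb_n$ means $b_{n\sigma'}b_{n\sigma}$. The finite spin sums only affect constants. The symbol $\pm$ denotes a sign determined by the statistics. In double integrals, $v_a$ means $v_a(x-y)$.

Since $\|w\|_4\ge c$, we have
$$\|v_a\|_1=Ca\le CU\le CMJ.$$
In particular $a\ll\ell$. Lemma 1 gives $|\partial^jw_n(x)|\lesssim e^{-|x-n|}$ for $|j|\le2$, and
$$|w_n(x)w_m(y)-\delta_{nm}\varphi_n(x)^2|\lesssim\eta\,e^{-|x-n|-|x-m|}\qquad(|x-y|\le\ell).\tag{4}$$

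### A priori bounds

Write $\psi_x=\sum_mw_m(x)b_m+\psi_x^Q$. Energy conservation gives $\langle\mathcal T+\mathcal V\rangle_t\lesssim JN$. By (F1),
$$\iint v_a\|\pi_{xy}\Psi\|^2\lesssim JN,\qquad\langle\mathcal N_Q\rangle_t=\int\|\psi_x^Q\Psi\|^2\lesssim JN.\tag{5}$$
Let $D_n=B(n,\frac12)$ and
$$\|\Xi\|_n^2=\int_{D_n}\big(\|\psi_x\Xi\|^2+\|\nabla\psi_x\Xi\|^2\big)\,dx.$$
Since $-\Delta\le h+E$,
$$\|\Psi\|_n=O_2(1).\tag{6}$$

In Sections 4, 5 and 7 we may assume $\Psi_0\in H^2$. Indeed, normalized spectral truncations with respect to $\mathcal T+\mathcal V$ preserve (2), and the conclusions pass to the limit by Fatou's lemma.

### Lowest-band initial data

Suppose $\mathcal N_Q\Psi_0=0$. Put $s_n=\langle\mathcal N_n^2\rangle_0^{1/4}$ and $F=\sum_ns_n|w_n|$. Then $\|\pi_{xy}\Psi_0\|\le F(x)F(y)$, and $\|F\|_4\le C\|s\|_{\ell^4}\|w\|_4$ by Lemma 1. Young's inequality gives
$$\langle\mathcal T+\mathcal V\rangle_0\le JN+CU\sum_n\langle\mathcal N_n^2\rangle_0 .$$
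The sum is at most $KN$ under (3), and is always at most $N^2$. This proves the first claim of Remark 1.

### The one-body error

Let $\mathsf h=h+JW$. Let $d\Gamma(\mathsf k)$ be the quadratic part of $H_{\rm Hub}$, and put $\mathsf d=\mathsf h/J-\mathsf k$. By (1), (4) and Schur's test, $\|P\mathsf dP\|\lesssim\eta$. Also $Q\mathsf dP=QWP$. Hence
$$\sum_n\|\psi(\mathsf dw_n)\Psi\|^2=\langle d\Gamma(\mathsf dP\mathsf d)\rangle_t\le2\|P\mathsf dP\|^2N+2\|W\|_\infty^2\langle\mathcal N_Q\rangle_t\lesssim\eta^2N.\tag{7}$$

## 4. The scattering corrector

Fix a radial $\zeta\in C_c^\infty(B(0,\frac12))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,\frac13)$. Define
$$\kappa(x)=\omega(x/a)\zeta(x/\ell),\qquad\tilde v=v_a-(-2\Delta+v_a)\kappa.$$
By the scattering equation, $\tilde v$ is supported in $\ell/3\le|x|\le\ell/2$, where $|\tilde v|\le Ca\ell^{-3}$. Also $|\kappa(x)|\le Ca/|x|$. Therefore
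$$\int\tilde v=\int v_a(1-\kappa)=8\pi a,\qquad\|\tilde v\|_1\le Ca,\qquad\|\kappa\|_2+J^{1/2}\|\tilde v\|_2\le Ca\eta.\tag{8}$$

For a kernel $k$ let $\mathcal S(k)=\iint k(x,y)\pi_{xy}$. Define $S_n$, $I_n$ and $\tilde I_n$ as $\mathcal S(k)$ with, respectively,
$$k=\varphi_n(x)^2\kappa(x-y),\qquad\varphi_n(x)^2v_a(x-y),\qquad\varphi_n(x)^2\tilde v(x-y).$$
The operator $I_n$ occurs in the exact equations of motion where the Hubbard model has $Ub_nb_n$. We will show that their difference is close to $[S_n,H]$.

Separating two particles from the others in $H$ gives, for $k\in H^2(\mathbb R^6)$,
$$[\mathcal S(k),H]=\mathcal S\big((\mathsf h_x+\mathsf h_y+v_a)k\big)+\iiint k(x,y)\big(v_a(x-x')+v_a(y-x')\big)\psi_{x'}^*\psi_{x'}\pi_{xy}.\tag{9}$$

We need a cutoff on the number of particles near $n$. For $0\le\varepsilon\le1$ put
$$\zeta_n=\zeta(\cdot-n),\qquad G_n=e^{-\varepsilon\,d\Gamma(\zeta_n)},\qquad L=\min(N,1/\varepsilon).$$
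The operator $G_n$ commutes with $\mathcal V$, and $\psi_xG_n=e^{-\varepsilon\zeta_n(x)}G_n\psi_x$.

Let $f$ and $k$ be supported in $B(n,\frac13)$ in each variable. The number of particles in this ball is at most $d\Gamma(\zeta_n)$. The standard bounds on creation operators, applied to the adjoints, give
$$\|G_n\psi(f)\|\le CL^{1/2}\|f\|_2,\qquad\|G_n\mathcal S(k)\|\le CL\|k\|_2\tag{10}$$
on states with at most $N$ particles. By Cauchy–Schwarz in $x$, any vectors $\Xi_x$ satisfy
$$\Big\|G_n\iint k(x,y)\psi_y\Xi_x\Big\|\le CL^{1/2}\|k\|_2\Big(\int_{D_n}\|\Xi_x\|^2\Big)^{1/2}.\tag{11}$$
In particular,
$$\|G_nS_n\|\lesssim La\eta,\qquad\|G_nS_n\Psi\|=O_2(L^{1/2}a\eta).\tag{12}$$

**Lemma 2.** *Suppose $aL\le1$. There are numbers $e_n=O_2(a\eta)$ such that every $(N-2)$-particle vector $\Xi\in H^1$ satisfies*
$$\big|\big\langle([S_n,H]-I_n+Ub_nb_n)\Psi,G_n\Xi\big\rangle\big|\le e_n\big(L^{1/2}\|\Xi\|+\|b_n^*G_n\Xi\|+\|\Xi\|_n\big).$$

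*Proof.* Apply (9) with $k=\varphi_n(x)^2\kappa(x-y)$.

*The three-body term.* In the part containing $v_a(x-x')$, move $\psi_{x'}^*$ to the other side of the inner product and commute it through $G_n$. Then integrate in $y$ using (10). Since $\sup_x\|k(x,\cdot)\|_2\lesssim a\eta$, this part is
$$\lesssim L^{1/2}a\eta\iint_{D_n\times D_n}v_a(x-x')\,\|\pi_{xx'}\Psi\|\,\|\psi_{x'}\Xi\|\le(aL)^{1/2}O_2(a\eta J^{1/2})\,\|\Xi\|_n,$$
by Cauchy–Schwarz and (5). The part containing $v_a(y-x')$ is treated in the same way.

*The two-body term.* By the definition of $\tilde v$,
$$(\mathsf h_x+\mathsf h_y+v_a)k=\varphi_n(x)^2(v_a-\tilde v)(x-y)+2\operatorname{div}_y\big(\kappa(x-y)\nabla\varphi_n^2(x)\big)+k',$$
where $\|k'\|_2\lesssim\|\kappa\|_2\lesssim a\eta$. Integrate the divergence by parts and apply (11), with the two variables exchanged. By (6), the last two terms contribute at most $O_2(a\eta)L^{1/2}\|\Xi\|$. The first term gives $I_n-\tilde I_n$.

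*Comparison of $\tilde I_n$ with $Ub_nb_n$.* Expanding $\psi_x$ gives
$$\tilde I_n=\iint\varphi_n(x)^2\tilde v(x-y)\,\psi_y\psi_x^Q+\sum_m\psi(f_{nm})b_m,\qquad f_{nm}=\tilde v*(\varphi_n^2w_m).$$
By (11), (5) and (8), the integral contributes at most $O_2(a\eta)L^{1/2}\|\Xi\|$. For $m\ne n$ we have $\|f_{nm}\|_2\lesssim a\eta e^{-|n-m|}$. By (10) and $\|b_m\Psi\|=O_2(1)$, the sum of these terms obeys the same bound.

It remains to consider
$$\psi(f_{nn})b_n-Ub_nb_n=\pm b_n\psi(f_{nn}-Uw_n).$$
We have $\|f_{nn}\|_2\lesssim a$. By (4) and (8),
$$|\langle w_m,f_{nn}\rangle-U\delta_{nm}|\lesssim a\eta e^{-|n-m|}.$$
Consequently
$$\|\psi(f_{nn}-Uw_n)\Psi\|\lesssim a\eta\sum_me^{-|n-m|}\|b_m\Psi\|+a\Big(\int_{D_n}\|\psi_y^Q\Psi\|^2\Big)^{1/2}=O_2(a\eta).$$
This term therefore contributes at most $O_2(a\eta)\|b_n^*G_n\Xi\|$. ∎

Lemma 2 will be combined with the following consequence of the Schrödinger equation. For $B=B(t)$ preserving $H^2$,
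$$J\frac d{dt}\langle S_n\Psi,G_nB\Psi\rangle=i\langle[S_n,H]\Psi,G_nB\Psi\rangle+\big\langle S_n\Psi,\big(i[H,G_nB]+JG_n\dot B\big)\Psi\big\rangle.\tag{13}$$

## 5. The approximate Hubbard equation

Call an operator $A$ on $\mathcal F_X$ *admissible in $X$* if it is self-adjoint, commutes with $\mathcal N_X$, vanishes on $\{\mathcal N_X>M\}$, and has norm at most $1$. On the $N$-particle space such an $A$ is a polynomial in the $b_n,b_n^*$, so it preserves $H^2$. Define the defect
$$\mathcal R_t(A)=\langle A\rangle_t-\langle A\rangle_0-\int_0^t\langle i[H_{\rm Hub},A]\rangle_s\,ds.$$

**Proposition 3.** *Let $\Lambda$ be a cube with $|\Lambda|\le M$. For each $z\in\mathbb Z^3$ let $A_z$ be admissible in $z+\Lambda$. Then $\sum_z|\mathcal R_t(A_z)|\lesssim\eta^{1/3}N$.*

*Proof.* The defect is the time integral of $\langle i[H/J-H_{\rm Hub},A_z]\rangle$. Put
$$X=z+\Lambda,\qquad\nu_z=\|\mathcal N_X^{1/2}\Psi\|,\qquad\theta_z(x)=\sum_{m\in X}e^{-|x-m|},\qquad\psi_x^X=\sum_{m\in X}w_m(x)b_m.$$
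Then $\nu_z=O_2(1)$, $\sum_z\theta_z\lesssim1$ and $\int\theta_z\lesssim1$. By (5),
$$\iint v_a\,\theta_z(x)\|\pi_{xy}\Psi\|^2=O_1(J).\tag{14}$$

Any product of $A_z$ with at most four of the operators $b_m,b_m^*$, $m\in X$, has norm $\lesssim1$. If the product lowers the particle number, it annihilates the vacuum of $X$. It then maps $\Psi$ to a vector of norm $\lesssim\nu_z$.

An even operator $B$ on $\mathcal F_X$ commutes with the fields orthogonal to the modes of $X$. For any self-adjoint one-body operator $\mathsf o$, this gives
$$\langle\Xi,[d\Gamma(\mathsf o),B]\Psi\rangle=\sum_{m\in X}\Big(\langle\psi(\mathsf ow_m)\Xi,[b_m,B]\Psi\rangle-\langle[b_m,B^*]\Xi,\psi(\mathsf ow_m)\Psi\rangle\Big).\tag{15}$$
Similarly,
$$\langle\Xi,[\mathcal V,B]\Psi\rangle=\frac12\iint v_a\Big(\langle\pi_{xy}\Xi,[\pi_{xy},B]\Psi\rangle-\langle[\pi_{xy},B^*]\Xi,\pi_{xy}\Psi\rangle\Big),\tag{16}$$
$$[\pi_{xy},B]=[\psi_y^X\psi_x^X,B]+[\psi_y^X,B](\psi_x-\psi_x^X)\pm[\psi_x^X,B](\psi_y-\psi_y^X).\tag{17}$$

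**Step 1: reduction to on-site terms.** By (15) and (7), $\langle[d\Gamma(\mathsf d),A_z]\rangle_t=O_1(\eta)$.

Put $B_{zn}=[b_nb_n,A_z]$. In (17) insert $\psi_x-\psi_x^X=\sum_{m\notin X}w_m(x)b_m+\psi_x^Q$ and use (4). For $|x-y|\le\ell$ we get
$$\Big\|\Big([\pi_{xy},A_z]-\sum_{n\in X}\varphi_n(x)^2B_{zn}\Big)\Psi\Big\|\lesssim\theta_z(x)\big(\eta\nu_z+\mathcal E(x,y)\big),$$
where
$$\mathcal E(x,y)=\eta\sum_me^{-|x-m|}\|b_m\Psi\|+\|\psi_x^Q\Psi\|+\|\psi_y^Q\Psi\|.$$
By (5),
$$\iint v_a\,\mathcal E^2\lesssim a\eta^2N.\tag{18}$$
Hence $\iint v_a\theta_z(\eta\nu_z+\mathcal E)^2=O_1(J\eta^2)$. Now use (16), (14) and Cauchy–Schwarz. Subtracting the analogue of (16) for the Hubbard interaction, we obtain
$$\langle i[H/J-H_{\rm Hub},A_z]\rangle_t=-\frac1J\sum_{n\in X}\operatorname{Im}\big\langle(I_n-Ub_nb_n)\Psi,B_{zn}\Psi\big\rangle+O_1(\eta).\tag{19}$$

There are at most $M$ values of $n-z$, so we may fix one. Families are then indexed equivalently by $z$ or by $n$. Write $B=B_{zn}$, $S=S_n$ and $G=G_n$, and choose
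$$\varepsilon=\eta^{2/3}.$$
Then $aL\le1$.

**Step 2: inserting the cutoff.** Let $B'$ be $B$ or $b_nB$. We have
$$\psi_xB'=\psi_x^XB'\pm B'(\psi_x-\psi_x^X).$$
This identity, its gradient and (6) give $\|B'\Psi\|+\|B'\Psi\|_n=O_2(1)$.

Since $(1-G)^2\le\varepsilon\,d\Gamma(\zeta_n)$, it follows that $\|(1-G)B'\Psi\|=O_2(\varepsilon^{1/2})$. Furthermore,
$$b_n(1-G)=(1-G)b_n+G\,\psi\big((1-e^{-\varepsilon\zeta_n})w_n\big),\qquad\|b_n^*\Xi\|\le\|b_n\Xi\|+\|\Xi\|.$$
Thus $\|b_n^*(1-G)B\Psi\|=O_2(\varepsilon^{1/2})$ and $\|b_n^*GB\Psi\|=O_2(1)$.

Cauchy–Schwarz and (5) give $\|I_n\Psi\|=O_2(J)$. Also $U\|b_n\Psi\|=O_2(J)$. So replacing $B$ by $GB$ in the inner product in (19) costs $O_1(J\varepsilon^{1/2})$. Lemma 2, with $\Xi=B\Psi$, now yields
$$\langle(I_n-Ub_nb_n)\Psi,B\Psi\rangle=\langle[S,H]\Psi,GB\Psi\rangle+O_1(J\eta^{1/3}).\tag{20}$$

**Step 3: integration in time.** Put $\Xi=GS\Psi$ and $\beta=J\eta/\varepsilon=J\eta^{1/3}$. The operator $S$ commutes with all $\psi_x$. Hence (12) gives
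$$\|\Xi\|=O_2(\beta),\qquad\|\psi_x\Xi\|\lesssim\beta\|\psi_x\Psi\|,\qquad\|\pi_{xy}\Xi\|\lesssim\beta\|\pi_{xy}\Psi\|.\tag{21}$$
In particular $\langle S\Psi,GB\Psi\rangle=O_1(\beta)$.

We claim that also $\langle S\Psi,[H,GB]\Psi\rangle=O_1(\beta)$. We have $[H,G]=G\,d\Gamma(\mathsf D)$, where
$$\mathsf D=2\varepsilon\nabla\zeta_n\cdot\nabla+\varepsilon\Delta\zeta_n-\varepsilon^2|\nabla\zeta_n|^2.$$
Therefore
$$\langle S\Psi,[H,GB]\Psi\rangle=\langle\Xi,d\Gamma(\mathsf D)B\Psi\rangle+\langle\Xi,[d\Gamma(\mathsf h),B]\Psi\rangle+\langle\Xi,[\mathcal V,B]\Psi\rangle.$$

By (21), the first term is $\lesssim\beta\|\Psi\|_n\|B\Psi\|_n=O_1(\beta)$.

Since $|\mathsf hw_m(x)|\lesssim e^{-|x-m|}$, (15) and (21) show that the second term is
$$\lesssim(\beta\nu_z+\|\Xi\|)\int\theta_z(x)\|\psi_x\Psi\|\,dx=O_1(\beta).$$

By (16), (17) and (21), the third term is
$$\lesssim\iint v_a\,\theta_z(x)\|\pi_{xy}\Psi\|\big(\beta\nu_z+\|\Xi\|+\beta\|\psi_x\Psi\|+\beta\|\psi_y\Psi\|\big).$$
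This is $O_1(J\beta)$ by (14) and Cauchy–Schwarz, which proves the claim.

Integrating (13), with $\dot B=0$, gives
$$\int_0^t\langle[S,H]\Psi_s,GB\Psi_s\rangle\,ds=O_1(J\eta^{1/3}).$$
Together with (19) and (20), this proves the proposition. ∎

## 6. Stability on the lattice: proof of Theorem 1

In this section $\langle\cdot\rangle_t$ denotes expectation in either $\Psi_t$ or $\Psi_t^{\rm Hub}$. By (5), Proposition 3 and the choice of $\delta$, both evolutions satisfy
$$N-\frac NM\le\sum_n\langle\mathcal N_n\rangle_t\le N,\qquad\sum_z|\mathcal R_t(A_z)|\le\frac NM\tag{22}$$
for all families $(A_z)$ as in Proposition 3. For the Hubbard evolution the defect is zero. The first bound gives the claim about $\mathcal N_Q$.

We show that (22) and the initial state determine local expectations, up to a total error $CK^{-2}N$.

**Step 1: large occupations are rare.** Put $n_*=K^{40}$. Let $\Phi(s)=s^{16}$ on $[0,n_*]$, continued by its tangent line for $s>n_*$. This function is convex and satisfies
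$$\Phi(s)\le s^{16},\qquad s\Phi'(s)\le16\Phi(s),\qquad\Phi(cs)\le c^{16}\Phi(s)\quad(c\ge1).$$
Define
$$\chi(n)=\Big(1-\frac{|n|_\infty}{2K}\Big)_+,\qquad Y_z=\sum_n\chi(n-z)\mathcal N_n,\qquad F(t)=\sum_z\langle\Phi(Y_z)\rangle_t.$$
The function $F$ is bounded because $\Phi(s)\le\Phi'(n_*)s$. By Jensen's inequality and (3), $F(0)\le CK^{49}N$.

Only the hopping terms fail to commute with $Y_z$, and
$$[b_n^*b_m,\Phi(Y_z)]=b_n^*\big(\Phi(Y_z+\chi(m-z))-\Phi(Y_z+\chi(n-z))\big)b_m.$$
For $|n-m|\le R_0$ this vanishes unless $n,m\in z+\Lambda_{3K}$. With $Z_z=\mathcal N_{z+\Lambda_{3K}}$, the middle factor is at most $CK^{-1}\Phi'(Z_z+1)$ in absolute value. Since $b_n^*\Phi'(Z_z+1)b_n=\mathcal N_n\Phi'(Z_z)$, Cauchy–Schwarz gives
$$|\langle[H_{\rm Hub},\Phi(Y_z)]\rangle_t|\le\frac CK\langle Z_z\Phi'(Z_z)\rangle_t\le\frac CK\langle\Phi(Z_z)\rangle_t.$$
Moreover $Z_z\le2\sum_jY_{z+j}$, where $j$ runs over $\{0,\pm2K\}^3$. All these operators commute, so $\Phi(Z_z)\le C\sum_j\Phi(Y_{z+j})$. Hence
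$$\sum_z|\langle[H_{\rm Hub},\Phi(Y_z)]\rangle_t|\le\frac CKF(t).\tag{23}$$

Write $\Phi(s)=\Theta(s)+16n_*^{15}s-15n_*^{16}$. Then $0\le\Theta\le15n_*^{16}$, and $\Theta(s)=0$ for $s\ge n_*$. Since $\chi\ge1/(2K)$ on its support, $\Theta(Y_z)/(15n_*^{16})$ is admissible in $z+\Lambda_{2K-1}$.

The linear part sums over $z$ to a multiple of $\sum_n\mathcal N_n$. This operator commutes with $H_{\rm Hub}$, and its expectation changes by at most $N/M$. Thus (22) and (23) give
$$F(t)\le F(0)+\frac CK\int_0^tF(s)\,ds+\frac{Cn_*^{16}N}M.$$
By Gronwall's lemma, $F(t)\le CK^{49}N$ for $t\le K$. Since $Y_n\ge\mathcal N_n$,
$$\sum_n\langle\mathbf 1(\mathcal N_n>n_*)\rangle_t\le CK^{49}n_*^{-16}N=CK^{-591}N.\tag{24}$$

**Step 2: truncated observables.** The reduced density matrices commute with the local particle number. It therefore suffices to test them against self-adjoint, number-conserving operators $O_z$ on $\mathcal F_{z+\Lambda_K}$ with $\|O_z\|\le1$. After subtracting a constant, and at the cost of a factor $2$, we may assume that $O_z$ annihilates the local vacuum.

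Let $X=z+\Lambda_{K^{42}}$, and let $X^+$ be its $R_0$-neighbourhood. Then $|X^+|\le CK^{126}$. Let $\Pi$ project onto the states with $\mathcal N_n\le n_*$ for all $n\in X$. Put
$$d_z(s)=\langle1-\Pi\rangle_s^{1/2}\langle\mathcal N_{X^+}\rangle_s^{1/2}.$$
By (24) and Cauchy–Schwarz,
$$\sum_zd_z(s)\le CK^{126}K^{-591/2}N\le CK^{-169}N.\tag{25}$$

Let $H_X$ be the sum of the terms of $H_{\rm Hub}$ supported in $X$. Fix $t\le K$ and define
$$\bar H=\Pi H_X\Pi,\qquad A_z(s)=e^{i(t-s)\bar H}\,\Pi O_z\Pi\,e^{-i(t-s)\bar H}.$$
Then $A_z=\Pi A_z\Pi$, and $A_z$ annihilates the vacuum of $X$. We have $n_*|X|\le M$ and $\|\bar H\|\le CK^{207}$. So both $A_z(s)$ and $\dot A_z(s)/(CK^{207})$ are admissible in $X$. Also,
$$|\langle O_z-A_z(t)\rangle_t|\le2d_z(t).$$

Differentiating $\mathcal R_s(A_z(s))$ in $s$ gives
$$\langle A_z(t)\rangle_t-\langle A_z(0)\rangle_0=\int_0^t\langle i[H_{\rm Hub}-\bar H,A_z(s)]\rangle_s\,ds+\mathcal R_t(A_z(t))-\int_0^t\mathcal R_s(\dot A_z(s))\,ds.$$
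By (22), the absolute values of the last two terms sum over $z$ to at most $CK^{208}N/M$.

**Step 3: the remaining commutator.** Inside $X$ we have
$$(H_X-\bar H)A_z=(1-\Pi)H_X\Pi A_z.$$
Only hopping contributes to $(1-\Pi)H_X\Pi$, so its norm is at most $Cn_*|X|\le CK^{166}$. Hence
$$|\langle[H_X-\bar H,A_z(s)]\rangle_s|\le CK^{166}d_z(s).$$

The other contributing terms are $b_n^*b_m$ with $n\in X$, $m\notin X$ and $|n-m|\le R_0$, together with their adjoints. There are at most $C|X|$ of them. Since $\Pi b_n^*(1-\Pi)=0$,
$$[b_n^*b_m,A_z]=(1-\Pi)b_n^*A_zb_m+[\Pi b_n^*\Pi,A_z]\,b_m.$$
The expectation of the first term is at most $(n_*+1)^{1/2}d_z(s)$ in absolute value. The commutator in the second term has range in $\{\mathcal N_X\ge1\}$. So the expectation of that term is at most
$$\|[\Pi b_n^*\Pi,A_z(s)]\|\,\langle\mathcal N_{X^+}\rangle_s.$$

On $\operatorname{Ran}\Pi$, the operator $\bar H$ is a sum of on-site terms and of two-site terms with range $R_0$ and norm at most $Cn_*$. The Lieb–Robinson bound for such a Hamiltonian states that, if $O$ is supported in $Y$ and $O'$ is supported at distance $d$ from $Y$, then
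$$\|[e^{is\bar H}Oe^{-is\bar H},O']\|\le C|Y|\,\|O\|\,\|O'\|\,e^{Cn_*|s|-d}.$$
For tensor products this holds with arbitrary on-site terms [17]. For fermions it holds when $O$ is even [16]; in that case $\Pi=1$ and the on-site terms also have norm at most $n_*$.

Here $d\ge K^{42}/2$ and $n_*|s|\le K^{41}$. Thus $\|[\Pi b_n^*\Pi,A_z(s)]\|\le e^{-K}$ for large $K$.

Summing over $z$, integrating in time and using (25), we find
$$\sum_z|\langle O_z\rangle_t-\langle A_z(0)\rangle_0|\le C\big(K^{167-169}+K^{208}/M+K^{253}e^{-K}\big)N\le CK^{-2}N.$$
The numbers $\langle A_z(0)\rangle_0$ are the same for the two evolutions. Subtracting the two estimates and optimizing over each $O_z$ proves Theorem 1. ∎

## 7. Proof of Theorem 2

Now $a\le CKJ/N$. We use Section 4 with $\varepsilon=0$, so that $G_n=1$, $L=N$ and $aL\le1$. Put
$$b_\phi=\psi(\phi_t),\qquad A=b_\phi^*b_\phi,\qquad B_n=[b_nb_n,A]=2g_nb_nb_\phi.$$
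Then $\langle A\rangle_t=N(1-\alpha(t))$.

**Step 1: replacing $H/J$ by $H_{\rm Hub}$.** We claim that
$$\Big|\int_0^t\langle i[H/J-H_{\rm Hub},A]\rangle_s\,ds\Big|\lesssim\eta N.\tag{26}$$

By (7),
$$|\langle[d\Gamma(\mathsf d),A]\rangle_t|\le2\|\psi(\mathsf d\phi)\Psi\|\,\|b_\phi\Psi\|\lesssim\eta N.$$
Next, $[\pi_{xy},A]=(\phi(x)\psi_y+\phi(y)\psi_x)b_\phi$. By (4), $|g_n|\le1$ and $\|b_\phi\|\le N^{1/2}$,
$$\Big\|\Big([\pi_{xy},A]-\sum_n\varphi_n(x)^2B_n\Big)\Psi\Big\|\lesssim N^{1/2}\mathcal E(x,y)\qquad(|x-y|\le\ell).$$
Formula (16) holds for $A$ as well. With (5), (18) and $aN\lesssim J$, it gives
$$\Big|\langle i[H/J-H_{\rm Hub},A]\rangle_t+\frac1J\sum_n\operatorname{Im}\langle(I_n-Ub_nb_n)\Psi,B_n\Psi\rangle\Big|\lesssim\eta N.$$

Since $B_n$ commutes with all $\psi_x$,
$$N^{1/2}\|B_n\Psi\|+\|b_n^*B_n\Psi\|+\|B_n\Psi\|_n\le CN\big(\|b_n\Psi\|+\|\Psi\|_n\big)=O_2(N).$$
By Lemma 2, we may replace $I_n-Ub_nb_n$ by $[S_n,H]$ in the inner products, with error $O_1(a\eta N)=O_1(J\eta)$.

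By (12), $\|S_n\Psi\|=O_2(J\eta N^{-1/2})$. So (26) follows from (13) once we show
$$\|B_n\Psi\|+\|\dot B_n\Psi\|+\|[H,B_n]\Psi\|\lesssim N(|g_n|+|\dot g_n|).\tag{27}$$
Indeed, the right side is $O_2(N^{1/2})$, because $\|\dot g\|_{\ell^2}\lesssim1$.

The first two terms in (27) obey the bound by the definition of $B_n$. For the third, apply (9) to the kernel $2g_n\,w_n\otimes\bar\phi$. The $H^2$ and $L^\infty$ norms of $w_n$ and $\phi$ are $\lesssim1$, and the three contributions are bounded as follows.

- The one-body terms have norm $\lesssim N|g_n|$.
- The two-body term applied to $\Psi$ has norm $\lesssim|g_n|a^{1/2}(JN)^{1/2}$, by Cauchy–Schwarz and (5).
- Test the three-body term against a unit vector and argue as in Lemma 2, using $\|\psi(f)\|\le N^{1/2}\|f\|_2$. This gives a bound $\lesssim|g_n|N^{1/2}(JN)^{1/2}(aN)^{1/2}$.

Each is $\lesssim N|g_n|$. This proves (27), and hence (26).

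**Step 2: the lattice mean-field estimate.** We follow Pickl [21]. Put $\mathsf p=|\phi\rangle\langle\phi|$, $\mathsf q=1-\mathsf p$, and
$$\mathsf w=\sum_n|w_n\otimes w_n\rangle\langle w_n\otimes w_n|,\qquad\mathsf m=\sum_n|g_n|^2|w_n\rangle\langle w_n|.$$
Subscripts on these operators label particles. We have
$$H_{\rm Hub}=\sum_j\mathsf k_j+u\sum_{i<j}\mathsf w_{ij},\qquad A=\sum_j\mathsf p_j,\qquad\dot{\mathsf p}=-i[\mathsf k+\mu\mathsf m,\mathsf p].$$
The operator $T_{1j}=\mathsf w_{1j}-\mathsf m_1$ satisfies $\|T_{1j}\|\le1$ and $\mathsf p_jT_{1j}\mathsf p_j=0$. By symmetry of $\Psi$,
$$\frac1N\big|\langle\dot A+i[H_{\rm Hub},A]\rangle_t\big|=\mu|\langle[T_{12},\mathsf p_1]\rangle_t|\le2\mu\big(|\langle\mathsf q_1T_{12}\mathsf p_1\mathsf q_2\rangle_t|+|\langle\mathsf q_1\mathsf q_2T_{12}\mathsf p_1\mathsf p_2\rangle_t|\big).$$

Since $\|\mathsf q_j\Psi\|^2=\alpha$, the first expectation is at most $\alpha$. By symmetry, the second is at most
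$$\alpha^{1/2}\Big\|\frac1{N-1}\sum_{j\ge2}\mathsf q_jT_{1j}\mathsf p_1\mathsf p_j\Psi\Big\|\le\alpha^{1/2}\Big(\alpha+\frac1{N-1}\Big)^{1/2}\le\alpha+\frac1N.$$
To see the first inequality, expand the square of the norm. Diagonal terms are at most $1$. In a term with $j\ne k$, the projections $\mathsf q_j$ and $\mathsf q_k$ can be moved onto the two copies of $\Psi$, so that term is at most $\alpha$.

Combining this with (26) and the choice of $\delta$, we get
$$\alpha(t)\le\alpha(0)+\frac1K+4\mu\int_0^t\Big(\alpha(s)+\frac1N\Big)ds.$$
Gronwall's lemma, applied to $\alpha+1/N$, completes the proof. ∎
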